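\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\dimH}{\dim_{\mathrm H}}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Dimension results for dyadic approximation]{Hausdorff dimension results for dyadic approximation on the middle-third Cantor set}
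\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be the middle-third Cantor set, $\gamma$ its dimension and $\mu$ its natural measure. Let $W_2(\psi)$ be the set of $x$ with $\|2^nx\|<\psi(n)$ infinitely often. Velani's zero--one law for $\mu(W_2(\psi))$ was recently proved by Chow and Yu. We determine the size of the null sets in this law, up to a small exponential rate of approximation. There is $\tau_0>0$ such that
\[
\dimH(W_2(\psi)\cap C)=\gamma-\frac{\lambda}{1+\lambda}
\quad\text{if}\quad
\lambda:=\liminf_{n\to\infty}\frac{-\log_2\psi(n)}{n}<\tau_0 .
\]
This proves the dimension formula conjectured by Bugeaud and Durand on an initial interval of exponents. The main step is the estimate
\[
\mu\{x:\|2^nx-y\|<\delta\}=\delta e^{o(n)},
\]
uniform in $y$ and in $2^{-\tau_0n}\le\delta\le\frac12$. The results hold for arbitrary moving targets, all missing-digit sets and all multiplicatively independent bases.
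\end{abstract}

\maketitle

\section{Introduction}

Write $C$ for the middle-third Cantor set, that is, the set of sums $\sum_{j\ge1}a_j3^{-j}$ with every $a_j\in\{0,2\}$. Let $\gamma=\log2/\log3$ be its Hausdorff dimension and $\mu$ the Cantor--Lebesgue measure. The study of rational approximation to points of $C$ goes back to a question of Mahler~\cite{Mahler}. For unrestricted denominators there is now a Khintchine-type theorem, due to B\'enard, He and Zhang~\cite{BHZ}. We are concerned with denominators that are powers of a fixed integer $t\ge2$. For $\psi:\N\to[0,1]$ and a real sequence $\mathbf y=(y_n)$, put
\[
W_t(\psi,\mathbf y):=\{x\in[0,1]:\|t^nx-y_n\|<\psi(n)\text{ for infinitely many }n\},
\]
where $\|\cdot\|$ is the distance to $\Z$. We write $W_t(\psi)$ when $\mathbf y=0$.

For $t=3$, Levesley, Salp and Velani~\cite{LSV} found both the measure and the dimension of $W_3(\psi)\cap C$. For $t=2$ and monotonic $\psi$, Velani conjectured that $\mu(W_2(\psi))$ is $0$ or $1$ according as $\sum\psi(n)$ converges or diverges. The first partial results are in \cite{ACY,ABCY,Baker}. For $\psi(n)=n^{-\tau}$, Dai, Li, Wang and Wu~\cite{DLWW} proved that
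\begin{equation}\label{eq:DLWW}
\mu(W_2(\psi,\mathbf y))=\begin{cases}0&\text{if }\tau>\frac1\gamma-\frac{1-\gamma}{3-\gamma},\\ 1&\text{if }0<\tau<\frac{\gamma}{12}.\end{cases}
\end{equation}
Independently, Bandi~\cite{Bandi} obtained the ranges $\tau>2-\gamma$ and $\tau<(1-\gamma)/2$ for $W_2(\psi)$. Chow and Yu~\cite{CY} then proved Velani's conjecture in full.

These theorems do not say how large the null sets are. The expected answer was formulated by Bugeaud and Durand. For irrational $x$, let $v_t(x)$ be the supremum of those $v$ for which $\|t^nx\|<t^{-vn}$ holds infinitely often. For rational $x$ put $v_t(x)=0$.

\begin{conj}[\cite{BD}]\label{conj}
Suppose that $t$ is not a power of $3$. Then $v_t\le\gamma/(1-\gamma)$ on $C$, and for $0\le v\le\gamma/(1-\gamma)$,
\[
\dimH\{x\in C:v_t(x)\ge v\}=\frac1{1+v}+\gamma-1 .
\]
\end{conj}

Bugeaud and Durand supported this with results on a random model. For $t=2$ we are not aware of an earlier proof that $C$ contains even one point with $v_2(x)>0$. Put
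\[
\lambda_t(\psi):=\liminf_{n\to\infty}\frac{-\log\psi(n)}{n\log t}.
\]
Our main result is as follows.

\begin{thm}\label{thm:main}
There is $\tau_0>0$ such that, for every $\psi:\N\to[0,1]$ with $\lambda:=\lambda_2(\psi)<\tau_0$ and every real sequence $\mathbf y$,
\[
\dimH\bigl(W_2(\psi,\mathbf y)\cap C\bigr)=\frac1{1+\lambda}+\gamma-1 .
\]
\end{thm}

No monotonicity is assumed, and $\psi$ may vanish outside an arbitrarily sparse infinite set. The case $\lambda=0$ shows that all the null sets in \eqref{eq:DLWW} have full dimension in $C$. The proof works in other bases, and gives the formula in Conjecture~\ref{conj} on an interval.

\begin{cor}\label{cor}
If $t\geq2$ is not a power of $3$, there is $\tau_0(t)>0$ such that for $0\le v<\tau_0(t)$ the sets $\{x\in C:v_t(x)\ge v\}$ and $\{x\in C:v_t(x)=v\}$ both have dimension $\frac1{1+v}+\gamma-1$.
\end{cor}

\begin{rem}
We do not prove Conjecture~\ref{conj} in its whole range. Our $\tau_0$ is effectively computable but very small, and for $t=2$ the formula remains open for larger $v$. Some restriction is needed in the generality of Corollary~\ref{cor}. Indeed, $v_6(x)\ge v$ whenever $(1+v_3(x))\log3>(1+v)\log6$, and by \cite{LSV} such $x$ form a subset of $C$ of positive dimension for every $v$. So the formula fails for $t=6$ when $v$ is close to $\gamma/(1-\gamma)$.
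\end{rem}

These statements come from a counting result, which we give for general missing-digit sets. Let $b\ge3$, let $D\subset\{0,\dots,b-1\}$ with $2\le\#D<b$, and let $K_{b,D}$ be the set of sums $x=\sum_{j\ge1}x_jb^{-j}$ with every $x_j\in D$. Fixing $x_1,\dots,x_k$ defines a \emph{cylinder of level $k$}. Given a probability vector $\mathbf p$ on $D$ with positive entries, let $\mu_{\mathbf p}$ be the law of $x$ when the digits are independent with law $\mathbf p$.

\begin{thm}\label{thm:count}
Let $t\ge2$ be an integer with $\log t/\log b\notin\mathbb Q$, and let $0<\theta<1$. There is $\tau_0=\tau_0(b,t,D,\mathbf p,\theta)>0$ such that, for every $\varepsilon>0$ and all sufficiently large $n$,
\[
e^{-\varepsilon n}\,\delta\,\mu_{\mathbf p}(I)\le\mu_{\mathbf p}\{x\in I:\|t^nx-y\|<\delta\}\le e^{\varepsilon n}\,\delta\,\mu_{\mathbf p}(I)
\]
for all $y\in\R$, all $\delta\in[t^{-\tau_0n},\frac12]$ and all cylinders $I$ of level at most $\theta\log_b(t^n)$.
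\end{thm}

In particular, $2^nC$ is $2^{-\tau_0n}$-dense modulo $1$ for every large $n$. The estimates behind \eqref{eq:DLWW} and \cite{Bandi,CY} concern polynomially small $\delta$ and involve an average over $n$. Theorem~\ref{thm:count} reaches exponentially small $\delta$ for each individual $n$. On the other hand, it does not imply the zero--one law, because of the factors $e^{\pm\varepsilon n}$, and its threshold for $n$ is ineffective.

Theorem~\ref{thm:main} and Corollary~\ref{cor} are special cases of the following.

\begin{thm}\label{thm:dim}
Let $K=K_{b,D}$ and let $t\geq 2$ be an integer with $\log t/\log b\notin\mathbb Q$. There is $\tau_0=\tau_0(b,t,D)>0$ such that
\[
\dimH\bigl(W_t(\psi,\mathbf y)\cap K\bigr)=\dimH K-\frac{\lambda}{1+\lambda}
\]
for every $\mathbf y$ and every $\psi:\N\to[0,1]$ with $\lambda:=\lambda_t(\psi)<\tau_0$. For $0\le v<\tau_0$, the sets $\{x\in K:v_t(x)\ge v\}$ and $\{x\in K:v_t(x)=v\}$ have dimension $\dimH K-v/(1+v)$.
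\end{thm}

The proof of Theorem~\ref{thm:count} has three ingredients.

The first is a subexponential bound for a sum of Fourier coefficients at the frequencies $ht^n$, taken over exponentially many $h$ (Proposition~\ref{prop:fourier}). It gives the upper bound. Its arithmetic input is the theorem on sums of $S$-units; arguments of this kind for digit problems go back to Senge and Straus~\cite{SS}. To pass from long blocks of digits to single digits we follow Samorodnitsky's comparison of noise with erasures~\cite{Sam}, and we handle carries with Ginibre's inequality~\cite{Gin}.

The second is the existence of one solution, using only the digits in even positions (Proposition~\ref{prop:dense}). This is an analogue on the circle of the additive basis conjecture of \cite{JLPT}, which was recently proved in \cite{AB}. We derive it from a dimension-free criterion for the lattice translates of a cube to cover space, in the spirit of Kannan and Lov\'asz~\cite{KL}. To prove the criterion we minimize a functional on valuations, show that the minimizer is centred at a point, and apply Nadel vanishing. This strategy is adapted from work on Fujita's freeness conjecture \cite{Han,OAI}, and the functional is a finite version of one used in K-stability~\cite{HL}. The use of a function on the cube that varies little in every direction is borrowed from the solution of the Koml\'os conjecture~\cite{GFL}.

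The third ingredient turns one solution into the expected number. We deform the digit probabilities along a complex parameter. The first ingredient bounds the resulting holomorphic function from above, the second bounds it from below at one point, and the two-constants theorem carries the lower bound to $\mu_{\mathbf p}$.

Section~\ref{sec:prelim} collects preliminary lemmas. The Fourier estimate is proved in Section~\ref{sec:fourier} and the covering criterion in Section~\ref{sec:cover}. Sections~\ref{sec:count} and~\ref{sec:dim} contain the proofs of Theorems~\ref{thm:count} and~\ref{thm:dim}.

\medskip
\noindent{\bf Notation.} We write $e(x)=e^{2\pi ix}$, and $|\cdot|$ for the Euclidean norm. The symbols $\ll$, $O$ and $o$ have their usual meanings, and implied constants may depend on $b,t,D,\mathbf p,\theta$.

\section{Preliminary lemmas}\label{sec:prelim}

Fix $b,t,\theta$ as in Theorem~\ref{thm:count}, and put
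\[
Q=t^n,\qquad m=\lfloor\log_bQ\rfloor,\qquad m_0=\lfloor\theta\log_bQ\rfloor .
\]
Some prime $p\mid b$ satisfies $\ord_pt/\ord_pb<\log t/\log b$. Otherwise
\[
\log t\ge\sum_{p\mid b}\ord_pt\cdot\log p\ge\log t,
\]
and equality would make $\log t/\log b$ rational. Theorem~\ref{thm:count} becomes stronger as $\theta$ increases, so we may assume that $\theta>2/3$ and $\ord_pt/\ord_pb<\theta\log t/\log b$. Comparing $p$-adic orders, we see that for small $\tau_0$ and large $n$,
\begin{equation}\label{eq:nondiv}
b^{m_0}\nmid hQ\qquad\text{whenever }0<|h|\le Q^{2\tau_0}.
\end{equation}
The constant $\tau_0$ will be decreased finitely many more times.

We use the following consequence of the Subspace Theorem, due to Evertse and to van der Poorten and Schlickewei.

\begin{lem}[\cite{Ev}]\label{lem:Sunit}
Let $S$ be a finite set of primes, $r\in\N$ and $0<\varepsilon<1$. For an integer $z\ne0$, let $z^*$ be its largest positive divisor with no prime factor in $S$. If $z_0,\dots,z_r$ are integers with greatest common divisor $1$, with sum zero and with no vanishing non-empty proper subsum, then
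\[
z_0^*\cdots z_r^*\gg_{S,r,\varepsilon}\max_i|z_i|^{1-\varepsilon}.
\]
\end{lem}

\begin{lem}\label{lem:runs}
Let $r\in\N$ and let $n$ be large in terms of $r$ and $\tau_0$. Let $1\le B\le m_0\le k_1<\dots<k_r\le m$ be integers with $k_{i+1}-k_i\ge B$ and $rB\ge5\tau_0m$. If $h\in\Z$, $|h|\le Q^{2\tau_0}$ and $\|hQb^{-k_i}\|\le b^{-B}$ for all $i$, then $h=0$.
\end{lem}

\begin{proof}
Suppose that $h\ne0$. Choose $\varrho_i\equiv hQ\pmod{b^{k_i}}$ with $|\varrho_i|\le b^{k_i-B}$, and put $\varrho_{r+1}=hQ$. Let $u_0=\varrho_1$, and let $u_i=(\varrho_{i+1}-\varrho_i)b^{-k_i}$ for $1\le i\le r$. These are integers, and
\[
hQ=u_0+u_1b^{k_1}+\dots+u_rb^{k_r}.
\]
We have $|u_0|\le b^{k_1-B}$, $|u_i|\le2b^{k_{i+1}-k_i-B}$ for $1\le i<r$, and $|u_r|\le2|h|Qb^{-k_r}$. Each of these bounds is at least $1$, and their product is $2^r|h|Qb^{-rB}$.

Take a minimal subsum of the right side that equals $hQ$. By \eqref{eq:nondiv} it contains $u_0$. Let $g$ be the greatest common divisor of its terms. Divide the relation by $g$ and apply Lemma~\ref{lem:Sunit}, with $S$ the set of primes dividing $bt$. This gives
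\[
\Bigl(\frac{|h|Q}{g}\Bigr)^{1-\varepsilon}\ll_{r,\varepsilon}|h|\cdot\frac{|u_0|}{g}\prod_{i=1}^r\max(1,|u_i|)\le\frac{2^rh^2Qb^{-rB}}{g}.
\]
Hence $b^{rB}\ll_{r,\varepsilon}h^2Q^{\varepsilon}\le Q^{4\tau_0+\varepsilon}$. For $\varepsilon=\tau_0/2$ and large $n$ this contradicts $rB\ge5\tau_0m$.
\end{proof}

\begin{lem}\label{lem:geom}
For $y\in\R$ and $B\in\N$,
\[
\sum_{0\le i<B}\|b^iy\|\ll1+\sum_{0\le i<B}\|b^iy\|^4 .
\]
\end{lem}

\begin{proof}
Call $i$ large if $\|b^iy\|>1/(2b)$. There are at most $(2b)^4\sum_i\|b^iy\|^4$ large indices. If $i$ is not large, then $\|b^{i+1}y\|=b\|b^iy\|$. So each maximal run of indices that are not large contributes at most $1$ to the left side.
\end{proof}

For a discrete set $A$ in Euclidean space put $\rho_s(A)=\sum_{w\in A}e^{-\pi|w|^2/s^2}$. The following inequalities are immediate from Poisson summation; see \cite{Ban}.

\begin{lem}\label{lem:gauss}
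If $\cN$ is a lattice of rank $d$, $w$ is any vector and $s>0$, then
\[
\rho_s(\cN)\ge\frac{s^d}{\det\cN},\qquad\rho_{\sqrt2s}(\cN)\le2^{d/2}\rho_s(\cN),\qquad\rho_s(\cN+w)\le\rho_s(\cN).
\]
\end{lem}

\section{Fourier estimates}\label{sec:fourier}

For $h\in\Z$ put $E_j(h)=1-\cos(2\pi hQb^{-j})$. Then
\[
8\|hQb^{-j}\|^2\le E_j(h)\le2\pi^2\|hQb^{-j}\|^2 .
\]

\begin{prop}\label{prop:fourier}
Let $\beta>0$. If $\tau_0$ is small in terms of $b,t,\theta,\beta$, then, uniformly for $1\le H\le Q^{3\tau_0/2}$,
\[
\sum_{h\in\Z}e^{-\pi h^2/H^2}\exp\Bigl(-\beta\sum_{m_0<j\le m}E_j(h)\Bigr)\le e^{o(n)}.
\]
\end{prop}

For arbitrary coefficients $J_j\ge0$, consider
\begin{equation}\label{eq:Z}
\mathcal Z=\sum_{h\in\Z}e^{-\pi h^2/H^2}\exp\Bigl(-\sum_{m_0<j\le m}J_jE_j(h)\Bigr).
\end{equation}
The summands, divided by $\mathcal Z$, form a probability distribution on $\Z$. We write $\langle\cdot\rangle$ for its expectation.

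\begin{lem}\label{lem:ginibre}
For all $i,j$ we have $\Cov(E_i,E_j)\ge0$ and $\Var(E_j)\ge\frac13\langle E_j^2\rangle$.
\end{lem}

\begin{proof}
We use Ginibre's duplication of variables~\cite{Gin}. Let $h,h'$ be independent samples. Put $x=(h+h')/2$, $x'=(h-h')/2$ and $u_j=2\pi Qb^{-j}$. The law of $(x,x')$ on $(\frac12\Z)^2$ is proportional to
\[
\mathbf 1_{x-x'\in\Z}\;e^{-2\pi(x^2+x'^2)/H^2}\exp\Bigl(2\sum_jJ_j\cos(u_jx)\cos(u_jx')\Bigr).
\]
Expanding the last exponential shows that this kernel is positive semidefinite. So is the form $\mathfrak B(F,G)=\langle F(x)G(x')\rangle$. We have
\[
\cos(uh)-\cos(uh')=-2\sin(ux)\sin(ux').
\]
Hence $\Cov(E_i,E_j)=2\mathfrak B(F,F)\ge0$, where $F(x)=\sin(u_ix)\sin(u_jx)$.

Now take $i=j$ and put $a=\langle\cos(u_jh)\rangle$. Then $a\geq0$. To see this, expand $\exp(\sum_kJ_k\cos(u_kh))$ and use that $\sum_he^{-\pi h^2/H^2}\cos(uh)>0$ for every $u$. The law of $h$ is symmetric, so $\mathfrak B(F,1)=(1-a^2)/2$. By the Cauchy--Schwarz inequality,
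\[
\Var(E_j)\ge2\mathfrak B(F,1)^2\ge\tfrac12(1-a)^2=\tfrac12\langle E_j\rangle^2 .
\]
Therefore $\langle E_j^2\rangle=\Var(E_j)+\langle E_j\rangle^2\le3\Var(E_j)$.
\end{proof}

\begin{lem}\label{lem:block}
There are $c=c(b)>0$ and $\kappa=\kappa(b,\beta)\in(0,1)$ with the following property. Let $I$ be an interval of indices. Fix the coefficients $J_j\geq0$ outside $I$, and let $\mathcal Z(x)$ be the value of \eqref{eq:Z} when $J_j=x$ on $I$. Then for every $J\ge\beta$,
\[
\log\mathcal Z(\beta)\le(1-\kappa)\log\mathcal Z(0)+\kappa\log\mathcal Z(J)+J/c .
\]
\end{lem}

\begin{proof}
Let $f(x)=\log\mathcal Z(0)-\log\mathcal Z(x)$ and $E=\sum_{j\in I}E_j$. Then $f'=\langle E\rangle\geq0$. By Lemmas~\ref{lem:ginibre} and~\ref{lem:geom},
\[
-f''=\Var(E)\ge\frac13\sum_{j\in I}\langle E_j^2\rangle\ge cf'-1
\]
for some $c=c(b)>0$. It follows that $f'(x)\le1/c+e^{-c(x-\beta)}f'(\beta)$ for $x\ge\beta$. Also $f'(\beta)\le f(\beta)/\beta$, since $f$ is concave and $f(0)=0$. Integration gives
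\[
f(J)\le\Bigl(1+\frac1{c\beta}\Bigr)f(\beta)+\frac Jc .
\]
The lemma follows with $\kappa=c\beta/(1+c\beta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fourier}]
Assume that $\tau_0\le\kappa(1-\theta)/15$. Fix $L\in\N$ and $J\ge\beta$. Put $B=\lfloor(m-m_0)/L\rfloor$ and $k_i=m_0+iB$, and consider the blocks $(k_i-B,k_i]$ for $1\le i\le L$. Dropping the indices outside these blocks can only increase the sum in the proposition, which we call $\Sigma$.

For $S\subset\{1,\dots,L\}$, let $\mathcal Z_S$ be \eqref{eq:Z} with $J_j=J$ on the blocks indexed by $S$ and $J_j=0$ elsewhere. Applying Lemma~\ref{lem:block} to one block after another gives
\begin{equation}\label{eq:erasure}
\log\Sigma\le\EE\log\mathcal Z_S+LJ/c,
\end{equation}
where $S$ contains each index independently with probability $\kappa$. We always have $\mathcal Z_S\le1+H$.

Suppose that $\#S\ge\kappa L/2$, so that $B\,\#S\ge5\tau_0m$ for large $n$. The terms with $|h|>nH$ contribute at most $1$ to $\mathcal Z_S$. To each remaining $h$ and each $i\in S$, attach the word formed by the first $B$ digits in base $b$ of the fractional part of $hQb^{-k_i}$. These words determine $h$, by Lemma~\ref{lem:runs} applied to the difference of two values of $h$.

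If the first two digits of a number $y\in[0,1)$ differ, then $\|y\|\ge b^{-2}$. So each change of digit in the $i$th word contributes at least $8b^{-4}$ to the sum of the $E_j(h)$ over the $i$th block. Summing over all possible words, we get
\[
\mathcal Z_S\le1+b^L\bigl(1+be^{-8J/b^4}\bigr)^m .
\]
Now \eqref{eq:erasure} gives
\[
\frac{\log\Sigma}{m}\le O\bigl(\PP(\#S<\kappa L/2)\bigr)+be^{-8J/b^4}+O_{L,J}(1/m).
\]
Since $\kappa$ does not depend on $L$ or $J$, we may let $n\to\infty$ and then $L,J\to\infty$.
\end{proof}

\section{Covering by lattice translates of a cube}\label{sec:cover}

This section does not involve $b$ or $t$. We write $\mathbf e_1,\dots,\mathbf e_r$ for the standard basis of $\R^r$, and $\cL^*$ for the dual of a lattice $\cL$.

\begin{thm}\label{thm:cover}
There is an absolute constant $s>0$ with the following property. Let $\cL\subset\mathbb Q^r$ be a lattice of rank $r$. Suppose that
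\begin{equation}\label{eq:hyp}
\rho_s(\cN\cap\Z^r)\ge0.99^d\rho_s(\cN)
\end{equation}
for every subgroup $\cN\subset\cL^*$ of rank $d\ge1$. Then $\cL+[0,2.9]^r=\R^r$.
\end{thm}

Two features matter for us. The constant $s$ does not depend on $r$, and an interval of length $2.9$ can be placed so that it contains only two integers.

\subsection{Three lemmas}

Call a real function $F$ on the finite subsets of $\Z^r$ \emph{admissible} if it is increasing and translation invariant, $F(\emptyset)=0$, and
\[
F(A\cup A')+F(A\cap A')\le F(A)+F(A').
\]
If $F$ is admissible and $B$ is finite, then $A\mapsto F(A+B)$ is admissible.

\begin{lem}\label{lem:var}
There is an absolute constant $c_0>0$ for which the following holds, with
\[
\cV=\{2.8\,\mathbf e_1,\dots,2.8\,\mathbf e_r\}\cup\{\xi\in\R^r:|\xi|\le c_0\}.
\]
Fix $r$. For each large integer $T$ there are finitely many non-empty sets $A_i\subset\Z^r\cap[0,2.9T]^r$ and weights $\omega_i>0$ with this property. For any fixed $\xi_1,\dots,\xi_d\in\cV$ and $R>0$, the set
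\[
B_T(\xi_1,\dots,\xi_d;R)=\Z^r\cap\Bigl(\sum_{j=1}^d[0,\sqrt T]\,\xi_j+[-R,R]^r\Bigr)
\]
satisfies
\[
\sum_i\omega_iF(A_i+B_T)\le\Bigl(1+\frac{d+o(1)}{\sqrt T}\Bigr)\sum_i\omega_iF(A_i)
\]
as $T\to\infty$, uniformly over admissible $F$.
\end{lem}

\begin{proof}
Fix a non-zero $C^2$ function $g\ge0$ on $\R$ supported in $[0,0.1]$, and put $\phi(x)=\prod_{j=1}^rg(x_j)$. We first show that for every unit vector $\xi$ there is a finitely supported positive measure $\nu$, of mass at most an absolute constant $C_0$, such that
\begin{equation}\label{eq:deriv}
|\partial_\xi\phi|\le\phi*\nu .
\end{equation}
Choose a finitely supported positive measure $\nu_*$ with $g*\nu_*\ge1$ on $[0,0.1]$. By Taylor's formula and the inequality $g'^2\le2\|g''\|_\infty g$, there is an absolute $C_1$ such that
\[
g(x)(1+a+2a^2)\le g(x+\sigma)+C_1\sigma^2\le(g*\nu_\sigma)(x)
\]
whenever $g(x)>0$ and $\sigma\in\R$. Here $a=\sigma g'(x)/g(x)$ and $\nu_\sigma=\delta_{-\sigma}+C_1\sigma^2\nu_*$.

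Write $\xi=(\sigma_1,\dots,\sigma_r)$ and let $\nu=\bigotimes_j\nu_{\sigma_j}+\bigotimes_j\nu_{-\sigma_j}$. Its mass is at most $C_0:=2\exp(C_1\nu_*(\R))$. If $\phi(x)=0$, then $\partial_\xi\phi(x)=0$. Otherwise put $a_j=\sigma_jg'(x_j)/g(x_j)$, $S=\sum_{|a_j|\le1}a_j$ and $S'=\sum_{|a_j|>1}|a_j|$. The quantity $1+a+2a^2$ is at least $e^a$ for $|a|\le1$, and at least $1+|a|$ for $|a|>1$. Hence
\[
\frac{(\phi*\nu)(x)}{\phi(x)}\ge(e^S+e^{-S})(1+S')\ge|S|+S'\ge\frac{|\partial_\xi\phi(x)|}{\phi(x)} .
\]
This proves \eqref{eq:deriv}. We take $c_0=1/C_0$.

Extend an admissible $F$ to finitely supported functions $f\geq0$ on $\Z^r$ by $F(f)=\int_0^\infty F(\{f>u\})\,du$. The extension is increasing, translation invariant, positively homogeneous and subadditive~\cite{Lov}. Put $f_T(a)=\phi(a/T)$ and $U=\{0,\dots,\lfloor2.8T\rfloor\}^r$. For each non-empty level set $\{f_T>u\}$ with $u>0$, take the set $A_i=\{f_T>u\}+U$, and let $\omega_i$ be the length of the interval of $u$ giving that level set. Then $\sum_i\omega_iF(A_i)$ is the value at $f_T$ of the extension of $F(\cdot+U)$.

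Say that $B$ has \emph{cost} at most $\eta$ if $\sum_i\omega_iF(A_i+B)\le e^\eta\sum_i\omega_iF(A_i)$ for all admissible $F$. The cost of a Minkowski sum is at most the sum of the costs.

For a finite set $A$, the sequence $k\mapsto F(A+\{0,\dots,k-1\}\mathbf e_j)$ vanishes at $k=0$. It is concave, as one sees by applying the defining inequality to such a set and its translate by $\mathbf e_j$. Since $U$ is a summand of every $A_i$, the segment $\{0,\dots,k\}\mathbf e_j$ has cost at most $k/(2.8T)$. In particular, a fixed box has cost $O(1/T)$.

Next let $|\xi|\le c_0$, and let $B$ be obtained by rounding each point of $[0,\sqrt T]\xi$ to a nearest integer point. The function $f^+(a)=\max_{a'\in B}f_T(a-a')$ has level sets $\{f_T>u\}+B$. By Taylor's formula and \eqref{eq:deriv},
\[
f^+\le f_T+T^{-1/2}f_T*\nu'+O(1/T)\mathbf 1_{[-T,T]^r}.
\]
Here $\nu'$ is a positive measure on $\Z^r$ of mass at most $C_0|\xi|\le1$, obtained by dilating and rounding the atoms of the measure in \eqref{eq:deriv}. The last indicator function is dominated by a sum of $O(1)$ translates of $f_T$. By subadditivity, $B$ has cost at most $T^{-1/2}+O(1/T)$.

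Finally, $B_T$ lies in the sum of a fixed box and $d$ segments of these two kinds, each of cost at most $T^{-1/2}+O(1/T)$.
\end{proof}

Since $e/2.8<0.971$, we can now fix the absolute constant $s$ so that
\begin{equation}\label{eq:s}
e^2\bigl(2.8^{-2}+4s^{-2}c_0^{-2}\bigr)\le0.98^2 .
\end{equation}

\begin{lem}\label{lem:det}
Let $\cN\subset\R^r$ be a lattice with basis $n_1,\dots,n_d$, where $d\geq1$, that satisfies \eqref{eq:hyp}. Then there are $\xi_1,\dots,\xi_d\in\cV$ with $|\det(n_i\cdot\xi_j)|>e^d$.
\end{lem}

\begin{proof}
Suppose not. Let $\Pi$ be the matrix of the orthogonal projection onto the span $V$ of $\cN$. Write $\Pi_J$ for its principal submatrix indexed by $J$, and choose $J$ with $\#J=d$ and $\Pi_J$ invertible.

Given $J'\subset J$, take the vectors $2.8\,\mathbf e_j$ for $j\in J'$, together with $c_0$ times an orthonormal basis of the orthogonal complement in $V$ of $\{\Pi\mathbf e_j:j\in J'\}$. Our assumption gives
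\[
2.8^{\#J'}c_0^{\,d-\#J'}(\det\Pi_{J'})^{1/2}\det\cN\le e^d .
\]
We have $\det(\Pi_J+4s^{-2}\mathrm{Id})=\sum_{J'\subset J}(4s^{-2})^{d-\#J'}\det\Pi_{J'}$. So \eqref{eq:s} yields
\begin{equation}\label{eq:detbound}
\det(\Pi_J+4s^{-2}\mathrm{Id})^{1/2}\det\cN\le0.98^d .
\end{equation}

A vector $w\in V$ is determined by its coordinates $u=(w_j)_{j\in J}$, and $|w|^2=u\cdot\Pi_J^{-1}u$. Put $M=s^2\Pi_J+4\,\mathrm{Id}$. By Poisson summation,
\begin{align*}
\rho_s(\cN\cap\Z^r)&\le\sum_{u\in\Z^d}e^{-\pi u\cdot M^{-1}u}=(\det M)^{1/2}\sum_{u\in\Z^d}e^{-\pi u\cdot Mu}\\
&\le(\det M)^{1/2}\Bigl(\sum_{l\in\Z}e^{-4\pi l^2}\Bigr)^d\le1.001^d(\det M)^{1/2}.
\end{align*}
By \eqref{eq:detbound} and Lemma~\ref{lem:gauss}, this is at most $0.981^d\rho_s(\cN)$, contrary to \eqref{eq:hyp}.
\end{proof}

From now on $\cL$ is as in Theorem~\ref{thm:cover}, and $q$ is a positive integer with $\Lambda:=q\cL\subset\Z^r$.

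\begin{lem}\label{lem:image}
There are $\eta,R>0$ and a finite list of tuples from $\cV$ such that the following holds for all large $T$. For every surjective homomorphism $\chi:\Lambda\to\Z^d$ with $d\ge1$, some tuple $(\xi_1,\dots,\xi_d)$ in the list satisfies
\[
\#\chi\bigl(\Lambda\cap B_T(\xi_1,\dots,\xi_d;R)\bigr)\ge\bigl((e+\eta)\sqrt T/q\bigr)^d .
\]
\end{lem}

\begin{proof}
Fix a basis $l_1,\dots,l_r$ of $\Lambda$. Choose $\sigma>0$ with all $\sigma l_j\in\cV$, and an integer $M\ge\max(1,3/(q\sigma))^r$.

Suppose first that $d$ of the vectors $\chi(l_j)$ generate a subgroup of finite index at least $M$. The sums of at most $M$ terms $\pm\chi(l_1),\dots,\pm\chi(l_r)$ represent at least $M$ cosets of this subgroup. Take for the $\xi_i$ the corresponding $d$ vectors $\sigma l_j$. Then the image has at least $M(\sigma\sqrt T)^d\ge(3\sqrt T/q)^d$ elements, for an $R$ independent of $\chi$.

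Otherwise all $d\times d$ minors of $(\chi(l_j))_j$ are less than $M$ in absolute value. These minors determine $\ker\chi$, so there are only finitely many such $\chi$ up to automorphisms of $\Z^d$. Fix one and extend it linearly to $\R^r$. The coordinates of $x\mapsto\chi(qx)$ form a basis of a subgroup of $\cL^*$. By Lemma~\ref{lem:det} there are $\xi_j\in\cV$ with $|\det(\chi(\xi_j))_j|>(e/q)^d$. The group $\Lambda\cap\ker\chi$ has full rank in $\ker\chi$. Hence, for suitable $R$, the image contains every integer point of the parallelepiped $\sum_j[0,\sqrt T]\chi(\xi_j)$. The number of these points is asymptotic to its volume.
\end{proof}

\subsection{Valuations and multiplier ideals}

Let $\T=(\mathbb C^*)^r$, with coordinates $z_1,\dots,z_r$. By a \emph{valuation} we mean a quasi-monomial valuation centred on $\T$; see \cite[\S\S3--5]{JM}. Such a $v$ is specified by a proper birational morphism $X\to\T$ with $X$ smooth, components $E_1,\dots,E_l$ of a simple normal crossing divisor that contains the exceptional locus, a component $W$ of $\bigcap_iE_i$, and weights $\alpha_i>0$. The value $v(P)$ is the least weight of a monomial in local equations of the $E_i$ that occurs in the expansion of $P$ along $W$. The \emph{centre} of $v$ is the image of $W$, and its \emph{log discrepancy} is
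\[
\ld(v)=\sum_i\alpha_i\bigl(1+\ord_{E_i}K_{X/\T}\bigr).
\]
The case $l=0$ is the trivial valuation. We use the following standard facts.

\begin{enumerate}
\item[(a)] Given finitely many non-zero polynomials and a log resolution of their product, every valuation can be replaced by one specified on that resolution, with the same values on these polynomials and no larger log discrepancy \cite[\S\S4--5]{JM}.
\item[(b)] Let $\Delta$ be an effective divisor with real coefficients and $\mathfrak a$ a non-zero ideal. The multiplier ideal $\cJ(\Delta;\mathfrak a^c)$ is trivial at $x$ if and only if $v(\Delta)+cv(\mathfrak a)<\ld(v)$ for every non-trivial $v$ whose centre contains $x$. This follows from (a) and the definition in \cite[\S9.2]{Laz}.
\item[(c)] The summation formula \cite{Tak,JowM}: $\cJ((\sum_k\mathfrak a_k)^c)$ is the sum of the ideals $\cJ(\prod_k\mathfrak a_k^{c_k})$ over all $c_k\ge0$ with $\sum_kc_k=c$.
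\item[(d)] Nadel vanishing \cite[\S\S9.2, 9.4]{Laz}: let $Y$ be smooth and projective, $L,L'$ divisors, $\Delta$ an effective $\mathbb Q$-divisor and $c>0$ rational. If $\mathfrak a\otimes\cO(L')$ is globally generated and $L-\Delta-cL'$ is ample, then $H^1(Y,\cO(K_Y+L)\otimes\cJ(\Delta;\mathfrak a^c))=0$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $\Gamma=\{z\in\T:z^a=1\text{ for all }a\in\Lambda\}$. This is a finite group with character group $\Z^r/\Lambda$. For a finite set $A\subset\Z^r$, let $V_A$ be the span of the monomials $z^a$ with $a\in A$.

Let $N$ be a large integer, put $T=qN$, and take the sets $A_i$ of Lemma~\ref{lem:var}. A \emph{piece} is a non-empty intersection of some $A_i$ with a coset of $\Lambda$. It inherits the weight $\omega_i$, and pieces from different indices $i$ are counted separately. A \emph{frame} is a choice of a basis of $V_A$ for each piece $A$. We list all members of a frame as $(P_k)$, with their weights $(w_k)$. Each $P_k$ has degree at most $2.9T$ in each variable, and its divisor is $\Gamma$-invariant. For a valuation $v$ and a frame, put
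\[
\Phi(v)=\ld(v)+\log\sum_kw_ke^{-v(P_k)/N}.
\]

\smallskip
\noindent\emph{Step 1: $\Phi$ attains its minimum over all valuations and frames.}
Fix a frame and a log resolution of $\prod_kP_k$. By (a), only valuations specified on this resolution matter. They form finitely many closed orthants, on each of which $\ld(v)$ and the $v(P_k)$ are linear in the weights. Monomials are units on $\T$, so some $v(P_k)$ vanishes, and $\Phi(v)\ge\ld(v)+\log\min_kw_k$. Hence the minimum for this frame is attained. Its value depends only on the numerical data of the resolution: the discrepancies, the multiplicities of the $P_k$, and which components meet.

Frames are parametrized by an algebraic variety. Resolving the generic member of the family, spreading out to an open subset and using Noetherian induction, we see that finitely many sets of numerical data suffice. So the minimum over all frames is attained. Fix a minimizing $v$.

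\smallskip
\noindent\emph{Step 2: if $N$ is large, the centre of $v$ is a point.}
Suppose that the centre $Z$ has dimension $d\ge1$. Choose a general point of $W$, with image $x\in Z$. Then $W\to Z$ is a submersion at this point. Moreover, for some set $J$ of $d$ indices, the functions $z_j-x_j$ with $j\in J$ are local coordinates on $Z$ at $x$. Take local coordinates on $X$ consisting of equations of the $E_i$, these $d$ functions, and further functions. In these coordinates $v$ is monomial with weights $(\alpha,0,0)$.

Order the exponents first by $\alpha$-weight, then by degree in the $J$-variables, then by total degree, and then lexicographically. Let $\ini(P)$ be the least exponent in the Taylor series of $P\neq0$, and let $\deg_JP$ be the degree of this exponent in the $J$-variables. The map $\ini$ is additive on products, and takes exactly $\dim V$ values on the non-zero elements of a finite-dimensional space $V$. A basis of $V$ on which these values are distinct has, for every $u$, the largest possible number of members with $v>u$. So we may assume that the minimizing frame consists of such bases.

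Let $v_\varepsilon$ be the monomial valuation with weights $(\alpha,\varepsilon,0)$. For small $\varepsilon>0$ we have $\ld(v_\varepsilon)=\ld(v)+\varepsilon d$ and $v_\varepsilon(P_k)=v(P_k)+\varepsilon\deg_JP_k$. Let $(a_k)$ be the probability vector proportional to $(w_ke^{-v(P_k)/N})$. Minimality gives
\begin{equation}\label{eq:firstorder}
\sum_ka_k\deg_JP_k\le dN .
\end{equation}
We shall contradict this inequality.

Extend the lexicographic monomial valuation of the field $\mathbb C(z_j:j\in J)$ to its finite extension $\mathbb C(Z)$. The values of the functions $z^a$ with $a\in\Lambda$ define a homomorphism $\chi$ from $\Lambda$ onto a group isomorphic to $\Z^d$. Monomials with distinct values are linearly independent on $Z$. Let $B=\Lambda\cap B_T(\xi_1,\dots,\xi_d;R)$ be the set that Lemma~\ref{lem:image} gives for $\chi$, and put
\[
G=\{\ini(P):P\in V_B,\ P|_Z\ne0\}.
\]
If $P|_Z\ne0$, then the part of $P$ of $\alpha$-weight zero is the Taylor series of $P|_Z$ in the $J$-variables. So we may regard $G$ as a subset of $\Z_{\ge0}^J$, and
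\begin{equation}\label{eq:G}
\#G=\dim(V_B|_Z)\ge\#\chi(B)\ge\bigl((e+\eta)\sqrt T/q\bigr)^d .
\end{equation}
Put $\iota=[\Z^r:\Lambda]$ and $B_0=\{0,\iota\}^r\subset\Lambda$. Products of the functions $z_j^\iota-x_j^\iota$ show that $\ini$ takes every value in $\{0,1\}^J$ on $V_{B_0}$.

Define
\[
F(A)=\sum_{\Lambda'\in\Z^r/\Lambda}\int_0^\infty e^{-u}\dim\Bigl(V_{A\cap\Lambda'}\big/\{P\in V_{A\cap\Lambda'}:v(P)>Nu\}\Bigr)\,du .
\]
Each dimension here is the rank of a family of vectors indexed by $A\cap\Lambda'$, and multiplication by a monomial preserves $v$. So $F$ is admissible. Equivalently, $F(A)$ is the sum of $e^{-u/N}$ over the $\alpha$-weights $u$ of all values of $\ini$ on the spaces $V_{A\cap\Lambda'}$.

For each piece $A$, split the values of $\ini$ on $V_A$ into \emph{fibres}, two exponents being in the same fibre if they agree outside the $J$-variables. Regard each fibre as a finite set $S\subset\Z_{\ge0}^J$, and let $a_S$ be the common value of $a_k$ on it. Thus $\sum_Sa_S\#S=1$. Multiplying polynomials shows that the corresponding fibre for $A+B+B_0$ contains $S+G+\{0,1\}^J$. The set $A+B+B_0$ lies in the same coset of $\Lambda$ as $A$. So Lemma~\ref{lem:var}, with $R+\iota$ in place of $R$, gives
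\begin{equation}\label{eq:growth}
\sum_Sa_S\,\#\bigl(S+G+\{0,1\}^J\bigr)\le1+\frac{d+o(1)}{\sqrt T}.
\end{equation}
The error term is independent of $v$, because the list in Lemma~\ref{lem:image} is finite.

The Brunn--Minkowski inequality for $S+[0,1]^J$ and $G+[0,1]^J$ gives
\[
\#\bigl(S+G+\{0,1\}^J\bigr)\ge\bigl((\#S)^{1/d}+(\#G)^{1/d}\bigr)^d\ge\#S\Bigl(1+d\Bigl(\frac{\#G}{\#S}\Bigr)^{1/d}\Bigr).
\]
Write $\EE$ for the average over fibres with weights $a_S\#S$. By \eqref{eq:G} and \eqref{eq:growth},
\[
\EE\bigl[(\#S)^{-1/d}\bigr]\le\frac{1+o(1)}{(e+\eta)N},\qquad\text{so}\qquad\EE\bigl[(\#S)^{1/d}\bigr]\ge(e+\eta-o(1))N .
\]
A probability density on $\R_{\ge0}^d$ whose coordinates have mean sum $u$ has entropy at most $d\log(eu/d)$. Apply this to the uniform density on $S+[0,1)^J$. It shows that the mean coordinate sum on $S$ is at least $(d/e)(\#S)^{1/d}-d/2$. Therefore
\[
\sum_ka_k\deg_JP_k\ge\frac de\bigl(e+\eta-o(1)\bigr)N-\frac d2>dN
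\]
for large $N$, contrary to \eqref{eq:firstorder}. Fix such an $N$, and let $x$ be the centre of $v$.

\smallskip
\noindent\emph{Step 3: the divisor $\Delta=N^{-1}\sum_ka_k\dv P_k$ satisfies
\begin{equation}\label{eq:lc}
v(\Delta)=\ld(v),\qquad v'(\Delta)\le\ld(v')
\end{equation}
for every non-trivial valuation $v'$ whose centre contains $x$.}
The equality follows by differentiating $\Phi(uv)$ at $u=1$. For the inequality, let $\varepsilon>0$ and put
\[
\lambda_k=v(P_k)+\varepsilon v'(P_k),\qquad c=\ld(v)+\varepsilon\ld(v').
\]
Some $\lambda_k$ is positive, since $v(\Delta)>0$. For a large $M$, let $\mathfrak a$ be the ideal generated by the $P_k^{n_k}$ with $\lambda_k>0$, where $n_k=\lceil M/\lambda_k\rceil$.

Suppose that $\cJ(\mathfrak a^{c/M})$ is trivial at $x$. By (c), there are $c_k\geq0$ with sum $c/M$ such that $\sum_kc_kn_k\dv P_k$ has trivial multiplier ideal at $x$. Applying (b) to $v$ and $v'$ gives $c>\sum_kc_kn_k\lambda_k\ge c$, which is absurd.

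So by (b) and rescaling, there is a valuation $v''$ with $v''(\mathfrak a)=M$ and $\ld(v'')\le c$. It satisfies $v''(P_k)\ge M/n_k$ whenever $\lambda_k>0$. Since $\Phi(v)\le\Phi(v'')$, letting $M\to\infty$ yields
\[
\Phi(v)\le\ld(v)+\varepsilon\ld(v')+\log\sum_kw_ke^{-(v(P_k)+\varepsilon v'(P_k))/N}.
\]
The derivative at $\varepsilon=0$ gives the inequality in \eqref{eq:lc}.

\smallskip
\noindent\emph{Step 4: conclusion.}
Let $Y=(\PP^1)^r$ and write $\cO(l)$ for $\cO(l,\dots,l)$. Regard each $P_k$ as a section of $\cO(\lfloor2.9T\rfloor)$. This extends $\Delta$ to a divisor on $Y$ of degree at most $2.9q$ in each factor. Put $l=\lfloor2.9q\rfloor+1$. Let $\mathfrak m$ be the ideal sheaf of the finite set $\Gamma x$, and choose $l'\geq1$ with $\mathfrak m\otimes\cO(l')$ globally generated. Choose a rational $c>0$ with $cl'<l-2.9q$.

Replace each $a_k$ by a slightly smaller rational number, obtaining a $\Gamma$-invariant $\mathbb Q$-divisor $\Delta'$. By \eqref{eq:lc} and (b), $\cJ(\Delta')$ is trivial near $x$. Since $v(\mathfrak m)>0$, we can also ensure that $v(\Delta')+cv(\mathfrak m)>\ld(v)$. Then $x$ is an isolated point of the zero set of $\cJ(\Delta';\mathfrak m^c)$, and by invariance so is every point of $\Gamma x$.

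We have $K_Y=\cO(-2)$. By (d), sections of $\cO(l-2)$ therefore take arbitrary prescribed values on $\Gamma x$. So the monomials $z^a$ with $a\in\{0,\dots,l-2\}^r$ restrict to all characters of $\Gamma$. In other words, $\{0,\dots,l-2\}^r+\Lambda=\Z^r$. Hence the closed set $\cL+[0,2.9]^r$ contains $q^{-1}\Z^r$. Since $q$ may be replaced by any of its positive multiples, this set is $\R^r$.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

Let $\mathcal E$ and $\mathcal F$ be the sets of even and of odd integers in $(m_0,m]$. We first show that the digits in $\mathcal E$ can reach any target.

\begin{prop}\label{prop:dense}
If $\tau_0$ is small and $n$ is large, then for every $u\in\R$ there are digits $c_j\in D$, for $j\in\mathcal E$, such that
\[
\Bigl\|Q\sum_{j\in\mathcal E}c_jb^{-j}-u\Bigr\|\le3Q^{-3\tau_0/2}.
\]
\end{prop}

\begin{proof}
Fix digits $d_0<d_1$ in $D$. Put $\alpha_j=(d_1-d_0)Qb^{-j}$, $H=\lceil Q^{3\tau_0/2}\rceil$ and $r=\#\mathcal E+1$. Consider the lattice
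\[
\cL=\Bigl\{\Bigl(a,\ H\Bigl(l+\sum_{j\in\mathcal E}a_j\alpha_j\Bigr)\Bigr):a\in\Z^{\mathcal E},\ l\in\Z\Bigr\}\subset\mathbb Q^r .
\]
It suffices to verify \eqref{eq:hyp}. Indeed, Theorem~\ref{thm:cover} then gives, for every $u'\in\R$, a point of $\cL$ in $[-0.95,1.95]^{\mathcal E}\times[Hu',Hu'+2.9]$. For this point every $a_j$ is $0$ or $1$, and $\|\sum_ja_j\alpha_j-u'\|\le3/H$. We then take $u'=u-Q\sum_{j\in\mathcal E}d_0b^{-j}$ and $c_j=d_0+(d_1-d_0)a_j$.

The dual lattice consists of the vectors
\[
w=\bigl((w_j)_{j\in\mathcal E},\,h/H\bigr)\qquad\text{with }h\in\Z\text{ and }w_j+h\alpha_j\in\Z\text{ for all }j .
\]
If $h=0$, then $w\in\Z^r$. Also $b^2w_{j+2}-w_j$ is always an integer, because $b^2\alpha_{j+2}=\alpha_j$.

Let $\cN\subset\cL^*$ have rank $d\ge1$. Choose $w\in\cN$ at random, with probability proportional to $e^{-\pi|w|^2/s^2}$. By Lemma~\ref{lem:gauss}, $\EE\exp(\pi|w|^2/(2s^2))\le2^{d/2}$. The inequalities of Jensen and Markov give
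\begin{equation}\label{eq:moments}
\EE|w|^2\le s^2d,\qquad\PP(|w|>n)\le2^{d/2}e^{-\pi n^2/(2s^2)}.
\end{equation}

Fix $\zeta>0$ with $\sum_{l\in\Z}e^{-\zeta l^2}\le1.002$. Then fix $L\in\N$ with $\exp(-\zeta(b^2+1)^2s^2/L)\ge0.998$, and assume that $\tau_0\le(1-\theta)/(21L)$. Put $B=\lfloor(m-m_0)/(4L)\rfloor$, so that $B\ge5\tau_0m$ for large $n$. Choose $L$ disjoint intervals $[k-2B,k]$ in $(m_0,m]$, each with $k$ even. To each of them attach the integer vector
\[
R(w)=(b^2w_{j+2}-w_j)_{j=k-2B,\,k-2B+2,\,\dots,\,k-2}.
\]
The sum of $|R(w)|^2$ over the $L$ intervals is at most $(b^2+1)^2|w|^2$. So we can fix an interval for which $\EE|R(w)|^2\le(b^2+1)^2s^2d/L$.

By the last inequality in Lemma~\ref{lem:gauss}, zero is a most likely value of $R(w)$. The values of $R$ form a group of integer vectors of rank at most $d$, and the projection onto some set of at most $d$ coordinates is injective on it. Therefore
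\[
1.002^d\,\PP(R(w)=0)\ge\EE e^{-\zeta|R(w)|^2}\ge e^{-\zeta\EE|R(w)|^2}\ge0.998^d .
\]

Suppose that $R(w)=0$ and $|w|\le n$, and put $h'=(d_1-d_0)h$. For large $n$ we have $|h'|\le bnH\le Q^{2\tau_0}$ and
\[
\|h'Qb^{-k}\|\le|w_k|=b^{-2B}|w_{k-2B}|\le b^{-B}.
\]
So $h=0$ by Lemma~\ref{lem:runs}. With \eqref{eq:moments} we obtain
\[
\PP(w\in\Z^r)\ge0.995^d-2^{d/2}e^{-\pi n^2/(2s^2)}\ge0.99^d .
\]
The last step holds for large $n$, uniformly in $\cN$, because $1\le d\le r\ll n$. This is \eqref{eq:hyp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let
\[
X=Q\sum_{m_0<j\le m}x_jb^{-j},
\]
where the $x_j$ are independent with law $\mathbf p$. Fixing the digits with $j\le m_0$ and with $j>m$ only changes the target. So it suffices to prove that $\PP(\|X-y\|<\delta)=\delta e^{o(n)}$, uniformly in $y$ and in $\delta\in[Q^{-\tau_0},\frac12]$.

Put $\sigma=\delta/n$ and
\[
G_\sigma(u)=\frac1\sigma\sum_{l\in\Z}e^{-\pi(u+l)^2/\sigma^2}=\sum_{h\in\Z}e^{-\pi\sigma^2h^2}e(hu).
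\]
Let $X_{\mathcal F}$ be the part of $X$ coming from odd $j$. Averaging over $u\in[0,1]$ shows that $\PP(\|X_{\mathcal F}-u\|\le\sigma)\ge2\sigma$ for some $u$. By Proposition~\ref{prop:dense} we can choose digits $c_j$ with
\[
\Bigl\|Q\sum_{j\in\mathcal E}c_jb^{-j}-(y-u)\Bigr\|\le\sigma .
\]
Write $\varphi(\xi)=\sum_{d\in D}p_d\,e(d\xi)$ and $\varphi_{j,z}(\xi)=(1-z)e(c_j\xi)+z\varphi(\xi)$. Consider the polynomial
\[
\Psi(z)=\sum_{h\in\Z}e^{-\pi\sigma^2h^2}e(-hy)\prod_{j\in\mathcal F}\varphi(hQb^{-j})\prod_{j\in\mathcal E}\varphi_{j,z}(hQb^{-j}).
\]
For $0\le z\le1$, this is the expectation of $G_\sigma(X-y)$ when the digits in $\mathcal E$ are given the laws $(1-z)\delta_{c_j}+z\mathbf p$. In particular,
\begin{equation}\label{eq:ends}
\Psi(1)=\EE G_\sigma(X-y),\qquad\Psi(0)\ge2e^{-4\pi}.
\end{equation}

We next bound $\Psi$ near $[0,1]$. Let $g$ be the greatest common divisor of the differences of elements of $D$. We have
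\[
1-|\varphi(\xi)|^2=\sum_{d,d'\in D}p_dp_{d'}\bigl(1-\cos2\pi(d-d')\xi\bigr),
\]
and $g$ is an integer combination of the numbers $d-d'$. So $|\varphi(\xi)|\le\exp(-c_1\|g\xi\|^2)$ for some $c_1>0$. Also $|\varphi(\xi)-e(c_j\xi)|\le2\pi b\|g\xi\|$. Hence, on the set $\Omega=\{z\in\mathbb C:\operatorname{dist}(z,[0,1])<\zeta\}$,
\[
|\varphi_{j,z}(\xi)|\le1+2\pi b\zeta\|g\xi\| .
\]
Put $\eta_j=\|ghQb^{-j}\|$. With unrestricted sums running over $(m_0,m]$, the inequality $\eta_j\le b\eta_{j+1}$ and Lemma~\ref{lem:geom} give
\[
\sum_j\eta_j^2\le1+(1+b^2)\sum_{j\in\mathcal F}\eta_j^2,\qquad\sum_j\eta_j\ll1+\sum_j\eta_j^2 .
\]
We can therefore choose $\zeta,\beta>0$, depending only on $b,D,\mathbf p$, such that for $z\in\Omega$ the product over $j$ in $\Psi(z)$ is $\ll\exp(-\beta\sum_jE_j(gh))$. Decrease $\tau_0$ as required by Proposition~\ref{prop:fourier}, and apply that proposition with $H=g/\sigma$. We obtain
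\begin{equation}\label{eq:sup}
\sup_{\Omega}|\Psi|\le e^{o(n)} .
\end{equation}

Taking $z=1$ gives $\PP(\|X-y\|\le\sigma)\le e^\pi\sigma\Psi(1)\le\sigma e^{o(n)}$ for every $y$. An interval of radius $\delta$ is covered by $n$ intervals of radius $\sigma$, so the upper bound follows.

For the lower bound, fix $0<\varepsilon<1$. Let $\omega>0$ be the harmonic measure at $0$ of the slit $[1-\varepsilon,1]$ in the domain $\Omega\setminus[1-\varepsilon,1]$. It does not depend on $n$. The two-constants theorem \cite[\S4.3]{Ran} states that
\[
|\Psi(0)|\le\Bigl(\max_{[1-\varepsilon,1]}|\Psi|\Bigr)^{\omega}\Bigl(\sup_\Omega|\Psi|\Bigr)^{1-\omega}.
\]
By \eqref{eq:ends} and \eqref{eq:sup}, some $z\in[1-\varepsilon,1]$ has $\Psi(z)\ge e^{-o(n)}$. The joint law of the digits for this $z$ has density at most $(1+\varepsilon/\min_dp_d)^m$ with respect to the original law. Thus $\Psi(1)\ge e^{-O(\varepsilon n)-o(n)}$. Since $\varepsilon$ is arbitrary, $\Psi(1)\ge e^{-o(n)}$.

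Finally, $G_\sigma\le2/\sigma$ everywhere, and $G_\sigma(u)\le2e^{-n^2}/\sigma$ when $\|u\|\ge\delta=n\sigma$. Hence
\[
\PP(\|X-y\|<\delta)\ge\tfrac12\sigma\Psi(1)-e^{-n^2}\ge\delta e^{-o(n)} .
\]
All these estimates are uniform in $y$ and $\delta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:dim}}\label{sec:dim}

In this section $\gamma=\log\#D/\log b=\dimH K$, and $\mu$ is $\mu_{\mathbf p}$ for the uniform vector $\mathbf p$. A cylinder of level $k$ has measure $b^{-\gamma k}$. We construct measures on $D^{\N}$, where distinct cylinders of the same level are disjoint, and push them forward to $K$.

Fix $\theta\in(1-\gamma,1)$ and take $\tau_0$ from Theorem~\ref{thm:count}, decreased so that
\begin{equation}\label{eq:theta}
(1-\gamma)(1+\tau_0)<\theta .
\end{equation}
Let $\lambda=\lambda_t(\psi)<\tau_0$ and $s_0=\gamma-\lambda/(1+\lambda)$. Then $s_0>0$ by \eqref{eq:theta}. We keep the notation $Q,m,m_0$, and put
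\[
A_n(\delta)=\{x\in K:\|Qx-y_n\|<\delta\}.
\]
Given $n$ and $\delta$, let $m_1$ be the least integer with $b^{-m_1}\le\delta/Q$. Let $U_n$ be the union of the cylinders of level $m_1$ that meet $A_n(\delta)$. Then
\begin{equation}\label{eq:sandwich}
A_n(\delta)\subset U_n\subset A_n(2\delta).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
\emph{The upper bound.} This is trivial if $\lambda=0$. Otherwise let $0<\lambda'<\lambda$ and $\delta=Q^{-\lambda'}$, so that $\psi(n)\le\delta$ for large $n$. By \eqref{eq:sandwich} and Theorem~\ref{thm:count}, $U_n$ consists of at most $Q^{\gamma(1+\lambda')-\lambda'+o(1)}$ cylinders, each of diameter at most $Q^{-1-\lambda'}$. The sum over $n$ of the $u$th powers of these diameters converges when $u>\gamma-\lambda'/(1+\lambda')$. Letting $\lambda'\to\lambda$ gives $\dimH(W_t(\psi,\mathbf y)\cap K)\le s_0$.

\smallskip
\emph{The lower bound.} Restrict $n$ to a sequence along which $\psi(n)=Q^{-\lambda+o(1)}$, and take $\delta=\psi(n)/2$. Then $m_1>m$ and $m_1=(1+\lambda+o(1))m$. By Theorem~\ref{thm:count},
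\begin{equation}\label{eq:lowerU}
\mu(U_n\cap I)\ge b^{-\lambda m-o(m)}\mu(I)\qquad\text{for $I$ of level }m_0 .
\end{equation}
A cylinder of level at least $m$ meets $O(1)$ of the intervals that make up $\{x:\|Qx-y_n\|<\delta\}$. Each of these intervals meets $O(1)$ cylinders of level $m_1$. Consequently
\begin{equation}\label{eq:upperU}
\mu(U_n\cap I)\ll b^{-\gamma(m_1-\max(k,m))}\mu(I)\qquad\text{for $I$ of level }k\le m_1 .
\end{equation}

Choose $n_1<n_2<\cdots$ in our sequence, with $n_1$ large, growing so fast that $m_1(n_{i-1})\le m_0(n_i)/i$. Put $\nu_0=\mu$. Define $\nu_i$ on each cylinder $I$ of level $m_0(n_i)$ by
\[
\nu_i|_I=\frac{\nu_{i-1}(I)}{\mu(U_{n_i}\cap I)}\,\mu|_{U_{n_i}\cap I}.
\]
The density of $\nu_i$ with respect to $\mu$ is constant on cylinders of level $m_1(n_i)$, so it is at most $b^{\gamma m_1(n_i)}$. The $\nu_i$ converge to a probability measure $\nu$, which agrees with $\nu_i$ on cylinders of level at most $m_0(n_{i+1})$. It is carried by $\bigcap_iU_{n_i}$, which lies in $W_t(\psi,\mathbf y)\cap K$ by \eqref{eq:sandwich}.

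Let $I$ have level $k$ with $m_0(n_i)<k\le m_0(n_{i+1})$, and write $n=n_i$. By \eqref{eq:lowerU} and the bound on the density of $\nu_{i-1}$,
\[
\nu(I)\le b^{\lambda m+o(m)}\mu(U_n\cap I).
\]
There are three cases.
\begin{itemize}
\item If $k\ge m_1$, then $\lambda m\le k\lambda/(1+\lambda)+o(m)$. So $\nu(I)\le b^{-s_0k+o(m)}$.
\item If $m\le k<m_1$, then \eqref{eq:upperU} gives
\[
\nu(I)\le b^{\lambda m-\gamma m_1+o(m)}=b^{-s_0m_1+o(m)}\le b^{-s_0k+o(m)}.
\]
\item If $m_0<k<m$, then \eqref{eq:upperU} gives $\nu(I)\le b^{-\gamma k+(1-\gamma)\lambda m+o(m)}$. By \eqref{eq:theta} we have $(1-\gamma)m\le k/(1+\lambda)$. So again $\nu(I)\le b^{-s_0k+o(m)}$.
\end{itemize}
Since $m\ll k$, we have $\nu(I)\le b^{-(s_0-o(1))k}$ for all cylinders of level $k$, as $k\to\infty$. By the mass distribution principle \cite[Chapter~4]{Fal}, every set of positive $\nu$-measure has dimension at least $s_0$. This proves the first assertion.

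\smallskip
\emph{Exact exponents.} Take $\mathbf y=0$ and $\psi(n)=t^{-vn}$ with $0\le v<\tau_0$. The upper bound shows that $\{x\in K:v_t(x)\ge v\}$ has dimension at most $s_0$. It also shows that $\{x\in K:v_t(x)>v\}$ is a countable union of sets of dimension less than $s_0$. This set is therefore $\nu$-null, and so is the set of rationals. Hence $v_t(x)=v$ for $\nu$-almost every $x$, and $\{x\in K:v_t(x)=v\}$ has dimension at least $s_0$.
\end{proof}

\end{document}
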